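\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[includehead,margin=3.2cm]{geometry}
\swapnumbers
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Schur}{\mathbf{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
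\newcommand{\ot}{\otimes}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\op}[2]{\langle #1\,|\,#2\rangle}

\title{Sporadic quantum groups and their Schur algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}\noindent
We construct new quantum groups of types $B_n$, $C_n$, $F_4$ and $G_2$ over $\C$, in which long and short roots carry the same parameter. Their generalized Schur algebras are cellular and quasi-hereditary, and their modules form rigid tensor categories with Weyl's character formula. These categories lift the representations of the algebraic group from characteristic $2$ or $3$. They admit no braiding, and their irreducible characters differ from those of Lusztig's quantum group at every complex parameter. We also prove a converse. Under two explicit hypotheses, every monoidal highest weight category over $\C$ with Weyl's characters is one of the new categories or a cocycle twist of one of Lusztig's. In characteristic $p$ the same argument determines the monoidal category of representations of a simple simply connected group from its characters, up to a twist.
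\end{abstract}
\maketitle

\section*{Introduction}\noindent
Doty and Giaquinto \cite{DG} develop the $q$-analogues of Donkin's generalized Schur algebras \cite{Do} from a presentation by idempotents and commutation relations. The Serre relations and the cellular structure then appear as consequences. Their presentation still makes sense when every simple root has a parameter of its own. We determine which parameters are possible, and find that the usual ones are not the only ones.

Our first main result is Theorem \ref{thm:sporadic}, with Corollary \ref{cor:nobraid}. Let $q$ have order $4$ in types $B_n$, $C_n$, $F_4$, and order $3$ in type $G_2$. Give all simple roots the same parameter $q$, and insert one root of unity into the commutation relations along the multiple bond. The resulting algebras are flat deformations of Donkin's algebras in characteristic $2$ or $3$. The familiar formulas for the coproduct fail for them. We show that their modules nevertheless have a canonical tensor product, determined by the commutation relations alone. Thus they define quantum groups in the quasi-Hopf sense, which we call sporadic. In particular, Drinfeld's uniqueness theorem for quantizations \cite{Dr} does not extend to monoidal deformations in mixed characteristic.

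The second part of the paper, beginning in Section \ref{sec:rank1}, starts from an abstract monoidal highest weight category with Weyl's characters. We assume no braiding, duality or fibre functor. Our second main result, Theorem \ref{thm:class}, identifies the category under two hypotheses. The first excludes degenerations of crystal type, such as the one studied in \cite{AS}. The second is automatic unless $q^2=-1\ne1$ and the rank is at least $3$. We do not classify the categories for which these hypotheses fail, and the theorem treats sporadic parameters only over $\C$. Corollary \ref{cor:modular}, on algebraic groups in characteristic $p$, needs no extra hypothesis.

The reconstruction problem goes back to Kazhdan and Wenzl \cite{KW}, who solved it for semisimple categories of type $A$. For semisimple braided categories of types $B$, $C$, $D$ and $G_2$ see \cite{TW,MW}. Skein theory gives uniqueness results for quantum $G_2$ and its deformations \cite{MPS,SS}; the nondegeneracy assumption of \cite{MPS} excludes cube roots of unity. Frenkel and Hernandez \cite{FH} allow independent parameters on long and short roots, but their interpolating algebras have no Serre relations. The twists by central characters are those of \cite{NY}.

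Several of our tools come from earlier work. The derivation of Serre relations from the adjoint action follows \cite[\S5]{DG}, and the higher Serre relations are Lusztig's \cite[Ch.~7]{Lu}. Lemma \ref{lem:unique} is modelled on his treatment of the quasi-$R$-matrix \cite[4.1.2]{Lu}. The functor and operators of Section \ref{sec:class} adapt a construction of Kazhdan and Lusztig \cite{KL}, as presented by Neshveyev and Tuset \cite{NT}. Those authors use a braiding to make the functor monoidal.

\section{Preliminaries}\noindent
We fix notation and define the categories to be studied.

\subsection{}
Let $G$ be a simple, simply connected Chevalley group. We write $X$ for its weight lattice, $X^+$ for the dominant weights, $\alpha_i$ and $\varpi_i$ ($i\in I$) for the simple roots and fundamental weights, and $W$ for the Weyl group. Put $\rho=\sum\varpi_i$, $Q=\sum\Z\alpha_i$, $Q^+=\sum\N\alpha_i$, and
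\[
\nu_i=\langle\alpha_i^\vee,\nu\rangle\quad(\nu\in X),\qquad b_{ij}=-\langle\alpha_i^\vee,\alpha_j\rangle .
\]
Let $\ell\in\{1,2,3\}$ be the largest multiplicity of a bond. Put $d_i=1$ for short roots and $d_i=\ell$ for long ones; if $\ell=1$, all roots count as short. The order on $X$ is dominance, and $\hgt$ is the linear function with $\hgt\alpha_i=1$. A dominant weight is a nonnegative combination of simple roots. A statement holds for \emph{deep} $\mu$ if it holds whenever all $\mu_i$ are large enough. The letter $\pi$ denotes a finite saturated subset of $X^+$.

\subsection{Weyl categories}
Let $k$ be an algebraically closed field. A \emph{Weyl category} is a $k$-linear abelian monoidal category $\cC$, with objects of finite length and biexact tensor product, such that:

(a) $\cC$ is a highest weight category with poset $X^+$. Its simple, standard and costandard objects are written $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$.

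(b) Objects with a $\Delta$-filtration are closed under $\ot$. So are the \emph{good} objects, that is, those with a $\nabla$-filtration.

(c) There is a ring homomorphism $\ch\colon K_0(\cC)\to\Z[X]$ taking $\Delta(\lambda)$ and $\nabla(\lambda)$ to the Weyl character of highest weight $\lambda$, and $\ch Y$ has nonnegative coefficients for every object $Y$.

\noindent
The finite dimensional modules for $G_k$, or for Lusztig's quantum group at any $q\in k^\times$, form a Weyl category \cite{Ja,Lu,Pa}. Every Weyl category is graded by $X/Q$. A \emph{cocycle twist} is obtained by multiplying the associator by a $3$-cocycle on $X/Q$.

\subsection{}\label{ss:E}
Let $q$ be a unit of a commutative ring $R$, and let $\qb{s}{N}$ be the balanced Gaussian binomial at $q$. Let $T$ be the shift operator on functions $\Z\to R$, and put
\[
\textstyle\cE_N(q)=\ker\prod_{t=0}^N(T-q^{N-2t})=\ker\sum_s(-1)^s\qb{N+1}{s}T^s .
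\]
Evaluation at $0,\dots,N$ identifies $\cE_N$ with $R^{N+1}$, so its formation commutes with base change. It is spanned by the translates of $s\mapsto\qb{s}{N}$, and $\cE_N\cE_{N'}\subseteq\cE_{N+N'}$. Indeed, the inclusions involved are clear over $\Q(v)$, hence over $\Z[v,v^{-1}]$, and spanning follows by triangularity.

\section{The algebra $\Schur_\q(\pi)$}\noindent
We introduce independent parameters into the presentation of \cite{DG}, written with divided powers.

\subsection{Definition}\label{ss:def}
A \emph{parameter} $\q$ over $R$ consists of units $q_i\in R^\times$ and characters $\chi_i\colon X\to R^\times$ with $\chi_i(\alpha_i)=1$. Put
\[
\kappa_{ij}=\chi_i(\alpha_j),\qquad p_{ij}=\kappa_{ij}\kappa_{ji}.
\]
A \emph{module} is an $X$-graded $R$-module, with weight projections $1_\nu$, together with operators $E_i^{(a)}$, $F_i^{(a)}$ of degrees $a\alpha_i$, $-a\alpha_i$. They satisfy $E_i^{(0)}=F_i^{(0)}=1$ and

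(a)\quad $E_i^{(a)}E_i^{(b)}=\qb{a+b}{a}_iE_i^{(a+b)}$,\quad $F_i^{(a)}F_i^{(b)}=\qb{a+b}{a}_iF_i^{(a+b)}$;

(b)\quad $E_i^{(a)}F_j^{(b)}=F_j^{(b)}E_i^{(a)}$\quad for $i\ne j$;

(c)\quad $E_i^{(a)}F_i^{(b)}1_\nu=\sum_{r\ge0}\chi_i(\nu)^r\qb{a-b+\nu_i}{r}_iF_i^{(b-r)}E_i^{(a-r)}1_\nu$.

\noindent
The subscript $i$ means evaluation at $q_i$. We define $\Schur_\q(\pi)$ by these generators and relations, with $1_\nu=0$ for $\nu\notin W\pi$ and $\sum1_\nu=1$. Moving all $F$'s to the left shows that it is a finitely generated $R$-module. It has an anti-involution $*$ which fixes $1_\nu$ and interchanges $E_i^{(a)}$ with $F_i^{(a)}$. Over a field, $\Rep(\q)$ denotes the category of finite dimensional modules.

\subsection{Rank one}\label{ss:rank1}
An \emph{$i$-module} is defined in the same way, using the single index $i$. The operators $\widetilde E_i^{(a)}=E_i^{(a)}\chi_i^{-a}$ and $F_i^{(a)}$ make it a module for Lusztig's quantum $\mathfrak{sl}_2$ at $q_i$. If each coset of $\Z\alpha_i$ contains only finitely many weights, the weight spaces are therefore symmetric under the $i$th reflection \cite[5.2, 41.2]{Lu}.

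Put $K_i^\pm(\nu)=\chi_i(\nu)q_i^{\pm\nu_i}$. We tensor $i$-modules by the rules
\begin{equation}\label{eq:cop}
\begin{aligned}
E_i^{(n)}&\mapsto\textstyle\sum_{a+b=n}q_i^{ab}\,E_i^{(a)}(K_i^+)^b\ot E_i^{(b)},\\
F_i^{(n)}&\mapsto\textstyle\sum_{a+b=n}q_i^{-ab}\,F_i^{(a)}\ot(K_i^-)^aF_i^{(b)} .
\end{aligned}
\end{equation}
If $\chi_i$ acts on the second factor by a scalar $x$, this is Lusztig's tensor product after the first factor is twisted by $\widetilde E_i\mapsto x^{-1}\widetilde E_i$, $F_i\mapsto xF_i$. Over a field, the finite dimensional $i$-modules form a rigid monoidal category.

\subsection{Admissible parameters}\label{ss:adm}
We call $\q$ \emph{admissible} if, for all $i\ne j$, $r\ge0$ and $f\in\cE_r(q_j)$, the function
\begin{equation}\label{eq:adm}
s\longmapsto p_{ij}^{-rs}f(b_{ji}s)\quad\text{lies in }\cE_{rb_{ij}}(q_i).
\end{equation}
We call $\q$ \emph{standard} if $q_i=q^{d_i}$ for some $q$ and every $\chi_i$ is trivial on $Q$.

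Now let $\ell>1$ and let $R$ be a domain. Let $q\in R$ have order $4$ if $\ell=2$ and order $3$ if $\ell=3$, and put $\varepsilon=q^\ell=\pm1$. We call $\q$ \emph{sporadic} if each $\chi_i$ has $\ell$-power order and
\[
q_i=q\ \text{ for all }i,\qquad
p_{ij}=\begin{cases}\varepsilon q&\text{if $i,j$ are joined by the multiple bond},\\ 1&\text{otherwise.}\end{cases}
\]
Such parameters exist over $\C$: prescribe the $\chi_i$ on the simple roots and extend them to $X$.

\begin{lem}
Standard and sporadic parameters are admissible.
\end{lem}

\begin{proof}
In the standard case we may check \eqref{eq:adm} over $\Q(v)$, with $f$ an exponential. It then follows from $d_jb_{ji}=d_ib_{ij}$.

In the sporadic case we may work over $\C$, and only the multiple bond needs attention. Suppose that $i$ is long, so $b_{ij}=1$ and $b_{ji}=\ell$. Since $q^2$ has order $\ell$, every root of $\prod_{t=0}^r(T-q^{r-2t})$ has multiplicity at most $\lfloor r/\ell\rfloor+1$, and $q^{-r}$ has exactly this multiplicity. Hence $f(\ell s)=\varepsilon^{rs}P(s)$ for a polynomial $P$ of degree at most $\lfloor r/\ell\rfloor$. The function in \eqref{eq:adm} is $q^{-rs}P(s)$, which lies in $\cE_r(q)$.

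If $i$ is short, the function in \eqref{eq:adm} is killed by $\prod_{t=0}^r(T-\varepsilon^rq^{-2t})$. This divides $\prod_{t=0}^{r\ell}(T-q^{r\ell-2t})$.
\end{proof}

\section{Quantum Serre relations}\noindent
The Serre relations hold on finite modules for every parameter. Admissibility is what makes them compatible with the commutation relations.

\subsection{}
For $i\ne j$, $m>nb_{ij}$ and $c\in\cE_{m-nb_{ij}-1}(q_i)$, define the \emph{Serre element}
\[
\textstyle\Sigma_{n,m}(c)=\sum_{s=0}^m(-1)^s\kappa_{ij}^{-ns}\,c(s)\,F_i^{(m-s)}F_j^{(n)}F_i^{(s)} .
\]
It is zero for $n=0$, by \ref{ss:E}. Let $\ff$ be the algebra generated by the $F_i^{(a)}$, subject to \ref{ss:def}(a) and the vanishing of all Serre elements. Let $\ee=\ff^*$ be the corresponding algebra in the $E_i^{(a)}$.

\begin{lem}\label{lem:serre}
Let $\q$ be arbitrary, and let $Y,Y'$ be modules with finitely many weights.

{\rm(a)} Let $x\colon Y\to Y'$ be a nonzero linear map of degree $\nu$. If $x$ commutes with all $E_i^{(a)}$ for a given $i$, then $\nu_i\ge0$. If it commutes with all $F_i^{(a)}$, then $\nu_i\le0$.

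{\rm(b)} The Serre elements and their images under $*$ act as zero on $Y$.
\end{lem}

\begin{proof}
By symmetry we treat one half of each statement. Suppose that $x$ commutes with the $E_i^{(a)}$. Choose $g\colon X\to R^\times$ with $g(\mu+\alpha_i)=\chi_i(\nu)^{-1}g(\mu)$. Then $y=xg$ commutes with the $\widetilde E_i^{(a)}$. Thus $y$ is a highest weight vector of weight $N=\nu_i$ for the action $u\cdot y=\sum u_{(2)}\,y\,S^{-1}(u_{(1)})$ of quantum $\mathfrak{sl}_2$ on $\Hom_R(Y,Y')$. Symmetry of weights gives $N\ge0$ and
\begin{equation}\label{eq:ad}
0=F_i^{(m)}\cdot y=\textstyle\sum_s(-1)^sq_i^{s(m-N-1)}F_i^{(m-s)}yF_i^{(s)}\qquad(m>N).
\end{equation}

Take $x=F_j^{(n)}$, so $N=nb_{ij}$. Use \eqref{eq:ad} with $m-d$ in place of $m$, and multiply on the right by $F_i^{(d)}$. This gives $\Sigma_{n,m}(c)=0$ for $c(s)=q_i^{s(m-d-N-1)}\qb{s}{d}_i$. For $0\le d<m-N$ these functions form a basis of $\cE_{m-N-1}$, by triangularity.
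\end{proof}

Let $\mathbf U_t$ be the algebra over $R[t_i:i\in I]$ with idempotents $1_\nu$ ($\nu\in X$), generated by $\ff$ and $\ee$, and subject to \ref{ss:def}(b), (c) with the $r$th term of (c) multiplied by $t_i^r$.

\begin{lem}\label{lem:stable}
Let $\q$ be admissible.

{\rm(a)} Multiplication gives an isomorphism $\bigoplus_\nu\ff\ot1_\nu\ot\ee\ot R[t]\to\mathbf U_t$.

{\rm(b)} Let $Y,Z$ be as in Lemma \ref{lem:serre}, and fix $l\in I$. On $Y\ot Z$ define $E_l^{(a)}$, $F_l^{(a)}$ by \eqref{eq:cop}, and for $i\ne l$ use $E_i^{(a)}\ot1$ and $1\ot F_i^{(a)}$. These operators satisfy the Serre relations. More precisely, $x\in\ff$ acts as $\sum_aF_l^{(a)}\ot r_a(x)(K_l^-)^a$ for well defined linear maps $r_a\colon\ff\to\ff$.
\end{lem}

\begin{proof}
Without the Serre relations, (a) follows from the diamond lemma: each ambiguity involves a single index or is resolved at once by \ref{ss:def}(b). Using $*$, it remains to check two facts about a Serre element $\Sigma=\Sigma_{n,m}(c)$ for the pair $i,j$:
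\begin{itemize}
\item $E_l^{(a)}\Sigma1_\nu$ is a combination of terms $\Sigma'E_l^{(a-r)}1_\nu$, with $\Sigma'$ a Serre element;
\item $r_a(\Sigma)$, computed without the Serre relations, is a Serre element.
\end{itemize}
The assertion of (b) for $\ee$ follows from that for $\ff$ by applying $*$ and replacing $q_l$ by $q_l^{-1}$. Both facts are trivial if $l\ne i,j$.

Let $l=j$. By \ref{ss:def}(b), (c),
\begin{equation}\label{eq:Ej}
E_j^{(a)}\Sigma_{n,m}(c)1_\nu=\textstyle\sum_rt_j^r\chi_j(\nu)^r\,\Sigma_{n-r,m}(cg_r)E_j^{(a-r)}1_\nu,
\end{equation}
where $g_r(s)=p_{ij}^{-rs}\qb{a-n+\nu_j+b_{ji}s}{r}_j$. Admissibility gives $g_r\in\cE_{rb_{ij}}(q_i)$, so $cg_r\in\cE_{m-(n-r)b_{ij}-1}(q_i)$, as required. Likewise $r_a(\Sigma)$ is a multiple of $\Sigma_{n-a,m}(cg)$ with $g(s)=p_{ij}^{-as}q_j^{-ab_{ji}s}$, and \eqref{eq:adm} applies again.

Let $l=i$. Replace $F_j^{(n)}$ by $y$ as in the preceding proof. Apart from overall units, all coefficients are then specializations from $\Z[v,v^{-1}]$. Over this ring the Serre elements of a given degree form a direct summand of the free module on the $F_i^{(m-s)}yF_i^{(s)}$, so we may check over $\Q(v)$. There they are spanned by the left and right multiples, by powers of $F_i$, of the single element $F_i^{(N+1)}\cdot y$. This element commutes with $\widetilde E_i$, being a highest weight vector. It is also killed by $r_1$, since the coefficient of $F_i^{(N-s)}yF_i^{(s)}$ in its image is a multiple of $q_i^s-q_i^s$. Both facts follow.
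\end{proof}

\begin{prop}\label{prop:pbw}
If $R$ is a field and $\q$ is admissible, then $\ff$ has character $\prod_{\alpha>0}(1-e^{-\alpha})^{-1}$. Hence $\ff$ is free for an admissible parameter over a discrete valuation ring.
\end{prop}

\begin{proof}
Fix $i$ and put $M=\ff/\sum_{a>0}\ff F_i^{(a)}$. In $M$, the element $r_a(xF_i^{(n)})$ (with $l=i$) is zero for $a<n$ and is a unit multiple of $x$ for $a=n$. So if $x$ runs through homogeneous lifts of a basis of $M$, the spanning set $\{xF_i^{(n)}\}$ of $\ff$ is a basis. Thus $\ch M=(1-e^{-\alpha_i})\ch\ff$.

By Lemma \ref{lem:stable}(a) there is a Verma module $\ff v$ of highest weight $0$, and by \ref{ss:def}(b), (c) the space $M$ is a quotient module of it. The Serre relations rewrite $F_i^{(m)}F_j^{(n)}$, for $m>nb_{ij}$, with more factors $F_i$ on the right. Hence each coset of $\Z\alpha_i$ contains only finitely many weights of $M$, and $\ch M$ is invariant under the $i$th reflection.

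Therefore $\ch\ff\cdot\prod_{\alpha>0}(1-e^{-\alpha})$ is $W$-invariant. It is supported in $-Q^+$, so it equals $1$.
\end{proof}

\subsection{}\label{ss:standard}
For a standard parameter, $\ff$ maps onto Lusztig's negative part, and so is isomorphic to it by the proposition. Thus the $\widetilde E_i^{(a)}$ and $F_i^{(a)}$ identify $\Rep(\q)$ with Lusztig's category. In particular, the parameter $\mathbf 1$ given by $q_i=\chi_i=1$ yields the rational $G$-modules \cite[II.1.20]{Ja}, and $\Schur_{\mathbf 1}(\pi)$ is Donkin's algebra.

For standard $\q$ the formulas \eqref{eq:cop} define a tensor product, which is a cocycle twist of Lusztig's. To see this, define a bicharacter $B$ on $Q\times X/Q$ by $B(\alpha_i,z)=\chi_i(z)$, and choose representatives $\dot x\in X$ for $x\in X/Q$. Rescaling $Y_\lambda\ot Z$ by $B(\lambda-\dot x,z)$, where $Y$ and $Z$ have classes $x$ and $z$, intertwines the two tensor products. It changes the associator by $B(\dot x+\dot y-(x+y)^{\textstyle\cdot},z)^{\pm1}$.

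\section{Tensor products}\label{sec:tensor}\noindent
For sporadic parameters the formulas \eqref{eq:cop} violate \ref{ss:def}(b). We keep only their leading terms. In this section $R$ is a field or a discrete valuation ring, and $\bar R$ is its residue field. A \emph{lattice} is a module which is free of finite rank over $R$.

\subsection{}
A \emph{product} of lattices $Y,Z$ is a module structure on the graded $R$-module $Y\ot Z$ such that
\begin{itemize}
\item $E_i^{(a)}-E_i^{(a)}\ot1$ strictly raises the height of the second factor;
\item $F_i^{(a)}-1\ot F_i^{(a)}$ strictly lowers the height of the first factor.
\end{itemize}
A graded map $J$ between products \emph{lies over} $\varphi\ot\psi$ if $J-\varphi\ot\psi$ strictly lowers the height of the first factor. A \emph{product system} for $Y_1,\dots,Y_n$ consists of module structures $Y_{rs}$ on all $Y_r\ot\cdots\ot Y_s$ such that $Y_{rr}=Y_r$ and $Y_{rs}$ is a product of $Y_{rc}$ and $Y_{c+1,s}$ for every cut $r\le c<s$.

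We decompose operators into components which are homogeneous in each factor. The \emph{transfer} $\gamma_c$ of a component at the cut $c$ is $\beta$ minus its degree on the factors left of the cut. Here $\beta=a\alpha_i$ for $E_i^{(a)}$, and $\beta=0$ for $F_i^{(a)}$ and $J$. Transfers add under composition. Relation \ref{ss:def}(c) is homogeneous if its $r$th term is given the additional transfer $r\alpha_i$ at every cut.

\begin{lem}\label{lem:unique}
Let $\varphi_r\colon Y_r\to Y_r'$ be homomorphisms of lattices, and let product systems be given on both sides.

{\rm(a)} There is a unique homomorphism $J_{12}\colon Y_{12}\to Y'_{12}$ over $\varphi_1\ot\varphi_2$.

{\rm(b)} There is a homomorphism $Y_{13}\to Y'_{13}$ lying over both $J_{12}\ot\varphi_3$ and $\varphi_1\ot J_{23}$.
\end{lem}

\begin{proof}
Let $n=2$ or $3$. Start with $J=\varphi_1\ot\varphi_2$, or with $J=J_{12}\ot\varphi_3+\varphi_1\ot J_{23}-\varphi_1\ot\varphi_2\ot\varphi_3$. The errors $[E_i^{(a)},J]$ and $[F_i^{(a)},J]$ then have transfers of positive height at every cut. Choose a transfer $(\gamma_c)$ of least total height occurring in them, and let $y$ and $x$ be the respective families of components.

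Define maps
\[
\partial u=([E_i^{(a)},u])_{i,a}\ \text{ on }\Hom(Y_1,Y_1')_{-\gamma_1},\qquad
\partial'u=([F_i^{(a)},u])_{i,a}\ \text{ on }\Hom(Y_n,Y_n')_{\gamma_{n-1}} .
\]
A weight of negative height is not dominant. So Lemma \ref{lem:serre}(a), applied over $\bar R$, shows that $\partial$ and $\partial'$ are split injective.

Take the commutator of $J$ with \ref{ss:def}(b), (c). The terms with $r>0$ have larger transfer, so $\partial x=\partial'y$, with $\partial$ acting on the first factor and $\partial'$ on the last. By split injectivity there is a unique $u$ with $\partial u=y$ and $\partial'u=x$. Replacing $J$ by $J-u$ removes this error and introduces only errors of larger total height. The process terminates. Uniqueness in (a) follows from the injectivity of $\partial$.
\end{proof}

\subsection{}
Call $\gamma\in Q^+$ \emph{mixed} if it lies in no $\N\alpha_i$. Consider the following condition on a parameter over a field.

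(V)\quad $\Ext^1_{\ee}(Y,Y')_{-\gamma}=0$ for all $Y,Y'\in\Rep(\q)$ and all mixed $\gamma$.

\begin{lem}\label{lem:V}
The parameter $\mathbf 1$ satisfies {\rm(V)} over any field.
\end{lem}

\begin{proof}
Let $U\subset G$ be generated by the positive root subgroups, and put $M=Y^*\ot Y'$. We must show that $H^1(U,M)_{-\gamma}=0$. Choose $i$ with $\langle\alpha_i^\vee,\gamma\rangle>0$, and let $U'$ be the unipotent radical of the corresponding minimal parabolic subgroup.

The groups $H^n(U',M)$ are modules for its Levi factor. Hence $H^1(U',M)$ has no $U/U'$-fixed vector of weight $-\gamma$. Moreover, $M^{U'}$ has no weight in $-\gamma+\Z\alpha_i$. Otherwise $M$ would have a $U$-fixed vector with weight in this coset, which contains no dominant weight. The Hochschild--Serre sequence now gives the result.
\end{proof}

\begin{prop}\label{prop:exist}
Let $\q$ be admissible, and suppose that {\rm(V)} holds over $\bar R$. Then any lattices $Y_1,\dots,Y_n$ have a product system.
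\end{prop}

\begin{proof}
We construct the $Y_{rs}$ by induction on length, with all transfers in $Q^+$. It is enough to describe $Y_{1n}$. We prescribe two kinds of components:

(i) those with $\gamma_c=0$ are the components of $E_i^{(a)}\ot1$ and $1\ot F_i^{(a)}$ on $Y_{1c}\ot Y_{c+1,n}$;

(ii) those with $\gamma_1$ not mixed are the components of \eqref{eq:cop} on $Y_1\ot Y_{2n}$.

\noindent
These prescriptions agree where they overlap, by (i) and (ii) for shorter intervals. Their transfers form an order ideal $\Gamma_0$ of $(Q^+)^{n-1}$.

The relations \ref{ss:def} and the Serre relations hold in every transfer in $\Gamma_0$. For (i) this is clear, since the terms with $r>0$ do not contribute. For $\gamma_1\in\N\alpha_l$ the contributing operators are those of Lemma \ref{lem:stable}(b). They satisfy the Serre relations by that lemma, the relations for the index $l$ by \ref{ss:rank1}, and the remaining relations by inspection.

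A solution on an order ideal $\Gamma\supseteq\Gamma_0$ is a multigraded $\mathbf U_t$-module over the monoid ring of $(Q^+)^{n-1}$ modulo the monomials outside $\Gamma$. Here $t_i$ acts by the monomial $(\alpha_i,\dots,\alpha_i)$. By Lemma \ref{lem:stable} and Proposition \ref{prop:pbw}, $\mathbf U_t$ is a flat deformation of $\ee\ot\ff$ with weight idempotents adjoined. The obstruction to adding a minimal new transfer $(\gamma_c)$ is thus a homogeneous class in $\Ext^2_{\ee\ot\ff}$ of $Y_1\ot\cdots\ot Y_n$ with itself. Over $\bar R$, by the K\"unneth formula, the relevant group is a summand of
\[
\bigoplus_{a+b=2}\Ext^a_\ee(Y_1,Y_1)_{-\gamma_1}\ot\End_{\bar R}(Y_2\ot\cdots\ot Y_{n-1})\ot\Ext^b_\ff(Y_n,Y_n)_{\gamma_{n-1}} .
\]
Since $(\gamma_c)\notin\Gamma_0$, the weight $\gamma_1$ is mixed and $\gamma_{n-1}\ne0$. The terms with $a=0$ or $b=0$ vanish by Lemma \ref{lem:serre}(a), and the other vanishes by (V). The normalized bar complexes in this degree have free terms of finite rank, so the group also vanishes over $R$.

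We can therefore extend the solution to all transfers. Only finitely many components are nonzero, and their sum is the required structure.
\end{proof}

\begin{thm}\label{thm:tensor}
Under the hypotheses of Proposition \ref{prop:exist}, the lattices form a monoidal category in which the tensor product $Y\circledast Z$ is any product of $Y$ and $Z$. It is biexact, multiplies characters, and commutes with base change. For standard $\q$ it is the tensor product of \ref{ss:standard}.
\end{thm}

\begin{proof}
By Lemma \ref{lem:unique}(a), products are functorial and unique up to canonical isomorphism. Exactness follows by filtering by the height of the first factor. A system for three lattices gives isomorphisms
\[
(Y_1\circledast Y_2)\circledast Y_3\cong Y_{13}\cong Y_1\circledast(Y_2\circledast Y_3).
\]
By Lemma \ref{lem:unique}(b), the composite is natural and independent of the system. A system for four lattices identifies all five bracketings with $Y_{14}$, and each arrow of the pentagon with the identity. The trivial module $R$ is a unit, since $Y$ is a product of $R$ and $Y$ in either order. Finally, the iterated tensor products of \ref{ss:standard} form product systems.
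\end{proof}

\section{Cellular bases in the sporadic case}\noindent
Let $\q$ be sporadic over $\C$. Let $\cO$ be the ring obtained from $\Z_\ell$ by adjoining $q$ and the values of the $\chi_i$, and fix a compatible embedding $\cO\subset\C$. It is a complete discrete valuation ring with residue field $\mathbb F_\ell$. Roots of unity of $\ell$-power order reduce to $1$, so $\q$ reduces to $\mathbf 1$. Thus lattices reduce to $G$-modules in characteristic $\ell$, and Theorem \ref{thm:tensor} applies over $\cO$.

Let $\Delta(\lambda)=\Schur_\q(\pi)1_\lambda$, where $\lambda$ is maximal in $\pi$. This is the universal highest weight module of highest weight $\lambda$ with finitely many weights. It does not depend on $\pi$, and it reduces to the Weyl module of $G$.

\begin{lem}\label{lem:flat}
Every $\Delta(\lambda)$ is a lattice. A lattice whose reduction has a Weyl filtration has a filtration by the $\Delta(\lambda)$.
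\end{lem}

\begin{proof}
Let $M$ be such a lattice and $\lambda$ a maximal weight of $M$. The map $\Delta(\lambda)\ot M_\lambda\to M$ is injective after reduction. Hence its source is free and the map splits over $\cO$. The cokernel is a lattice of the same kind. This proves the second assertion, and the first for every $\lambda$ occurring in such an $M$.

For any dominant $\lambda$, consider the quotient of the Verma module $\ff v_\lambda$ by $\sum_i\sum_{a>\lambda_i}\ff F_i^{(a)}v_\lambda$. This sum is a submodule by \ref{ss:def}(b), (c). As in Proposition \ref{prop:pbw}, the set of weights of the quotient is $W$-stable, hence finite. Its $\lambda$-weight space is $\cO$. Dividing by torsion gives a lattice whose reduction is a nonzero quotient of the Weyl module.

Thus every simple Weyl module of $G$ lifts to a lattice. This applies to the Steinberg modules $St_r$ of highest weight $(\ell^r-1)\rho$, and to minuscule or trivial modules $V$. The reduction of $St_r\circledast St_r\circledast V$ has a Weyl filtration. For large $r$, the multiplicity of a given $\lambda$ in it is the zero weight multiplicity of $\Delta(\lambda)^*\ot V$. This is positive for suitable $V$.
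\end{proof}

\begin{prop}\label{prop:cell}
The algebra $\Schur_\q(\pi)$ is free over $\cO$ and reduces to Donkin's algebra. It has a cellular basis $\{x_s1_\lambda x_t^*\}$, where $\lambda\in\pi$ and the $x_s\in\ff$ give a basis $\{x_s1_\lambda\}$ of $\Delta(\lambda)$. Over $\C$ it is quasi-hereditary, with standard modules $\Delta(\lambda)$.
\end{prop}

\begin{proof}
Fix $\nu\in W\pi$ and a deep $\mu$. From $\Delta(-w_0\mu)\circledast\Delta(\mu+\nu)$ remove successively the submodules $\Delta(\lambda)$ with $\lambda\notin\pi$, as in the preceding proof. The quotient $M$ is a lattice of rank
\[
\textstyle\sum_{\lambda\in\pi}\operatorname{rank}\Delta(\lambda)\cdot\operatorname{rank}\Delta(\lambda)_\nu=\dim\Schur_{\mathbf 1}(\pi)1_\nu .
\]
Its reduction is generated by the tensor product of a lowest and a highest weight vector, which has weight $\nu$. So $\Schur_\q(\pi)1_\nu$ maps onto $M$, and by Nakayama's lemma the map is an isomorphism. This proves freeness.

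The reduction has a basis of the stated form \cite[\S8]{DG}, and we lift the $x_s$ to $\ff$. For saturated $\pi'\subseteq\pi$, the basis elements with $\lambda\notin\pi'$ span the kernel of $\Schur_\q(\pi)\to\Schur_\q(\pi')$. Taking $\lambda$ maximal in $\pi'$ gives the cellular multiplication rule. Each cell contains the idempotent $1_\lambda$, which gives quasi-heredity.
\end{proof}

\begin{thm}\label{thm:sporadic}
Let $G$ have type $B_n$, $C_n$ $(n\ge2)$, $F_4$ or $G_2$, and let $\q$ be sporadic over $\C$. Then $\Rep(\q)$ is a rigid Weyl category. It is the generic fibre of a flat monoidal deformation, over $\cO$, of the category of $G$-modules in characteristic $\ell$. The character of its simple module $L(\ell\rho)$ differs from the corresponding character for Lusztig's quantum group at every complex parameter.
\end{thm}

\begin{proof}
Each simple module over $\C$ contains a lattice, namely the image of $\Delta(\lambda)$. So (V) holds for simple modules, by Lemma \ref{lem:V} and semicontinuity, and hence for all modules. By Theorem \ref{thm:tensor} and Proposition \ref{prop:cell}, $\Rep(\q)$ is a monoidal highest weight category with Weyl's characters, and it arises from the stated deformation. Lemma \ref{lem:flat} and its dual under $*$ show that $\circledast$ preserves $\Delta$-filtrations and $\nabla$-filtrations.

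Tilting modules of $G$ have no higher extensions with one another. Hence they lift to lattices, and so do their evaluation and coevaluation maps. The lifted zigzag maps are invertible by Nakayama's lemma. Every indecomposable tilting module over $\C$ is a summand of such a lift, and so has left and right duals.

Any module $Y$ is quasi-isomorphic to a bounded complex of tilting modules. It therefore has a dual $Y^\vee$, on either side, in the derived category. Since $\circledast$ is exact, adjunction shows that $Y^\vee$ has no cohomology in negative degrees. The coevaluation then factors through the tensor product of $Y$ and $H^0(Y^\vee)$. So the identity of $Y^\vee$ factors through $H^0(Y^\vee)$, and $Y^\vee$ is a module. This proves rigidity.

For any parameter, $\lambda-\alpha_i$ is a weight of $L(\lambda)$ if and only if $[\lambda_i]_i\ne0$. In the sporadic case $[\ell]_i=0$ for all $i$. For a standard complex parameter, $[\ell]_i=0$ at a short root forces $q^{2\ell}=1$, and then $[\ell]_j=\pm\ell\ne0$ at a long root.
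\end{proof}

\section{Reconstruction in the rank 1 case}\label{sec:rank1}\noindent
From now on $\cC$ is an arbitrary Weyl category over $k$, which we may take to be strict. We attach a parameter to each simple root.

\subsection{}
An object $Z$ has \emph{top} $\lambda$ if $L(\lambda)$ is a composition factor exactly once and all other factors are lower. Then $\Hom(\Delta(\lambda),Z)$ and $\Hom(Z,\nabla(\lambda))$ are lines in duality, and tops add under $\ot$. Choose nonzero maps
\[
c\colon\Delta(\lambda)\to\nabla(\lambda),\quad m\colon\nabla(\lambda)\ot\nabla(\mu)\to\nabla(\lambda+\mu),\quad d\colon\Delta(\lambda+\mu)\to\Delta(\lambda)\ot\Delta(\mu)
\]
with $m(c\ot c)d=c$. The failure of $m$ to be associative is a $3$-cocycle on $X^+$. Its class is
\[
\Omega\in H^3(X^+,k^\times)=\Hom(\textstyle\bigwedge^3X,k^\times).
\]
Concretely, $\Omega(\lambda,\mu,\nu)$ compares, on tops, the two ways of reversing three factors by the transpositions $m^{-1}m$. If $\Omega=1$, we rescale $m$ to be associative and unital. Then $d$ is coassociative.

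\subsection{}\label{ss:levi}
Fix $i$, and write $\alpha=\alpha_i$ and $\varpi=\varpi_i$. Order $X/\Z\alpha$ by the image of $Q^+$. Let $\cL$ be the direct sum, over the cosets $x$, of the Serre quotients $\cC_{\le x}/\cC_{<x}$. It is a monoidal highest weight category with weights $X^+$ and with the Clebsch--Gordan rules of $\mathfrak{sl}_2$. For $Z\in\cC_{\le x}$ and $\lambda\in x$, the spaces $\Hom(\Delta(\lambda),Z)$ and $\Hom(Z,\nabla(\lambda))$ are the same in $\cC$ and in $\cL$.

Put $\Phi=\{\eta\in X^+:\eta_i=0\}$ and $D=2\varpi-\alpha\in\Phi$. In $\cL$ the objects $V=\nabla(\varpi)$ and $k_\eta=\nabla(\eta)$, for $\eta\in\Phi$, are simple and tilting. A \emph{word} is a tensor product of these. Every indecomposable tilting object is a summand of a word. The map $m$ is invertible on $k_\eta\ot k_{\eta'}$, $k_\eta\ot V$ and $V\ot k_\eta$.

There are nonzero maps $\sigma\colon k_D\to V\ot V$ and $\tau\colon V\ot V\to k_D$, unique up to scalars. Put
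\[
z_i=(1\ot\tau)(\sigma\ot1),\qquad z_i'=(\tau\ot1)(1\ot\sigma).
\]
Computing $(\tau\ot\tau)(1\ot\sigma\ot1)$ in two ways shows that $z_i$ and $z_i'$ are both zero or both invertible. We call $\cC$ \emph{nondegenerate} if $z_i\ne0$ for all $i$.

\begin{lem}\label{lem:z}
If $L(\lambda-\alpha_i)$ is a composition factor of $\nabla(\lambda)$ for some $\lambda$, then $z_i\ne0$.
\end{lem}

\begin{proof}
The maps $\sigma\ot1$ and $1\ot\sigma$ have different images in $V^{\ot3}$. Otherwise $\sigma\ot1\ot1$ and $1\ot1\ot\sigma$ would have the same image, whereas $m\ot1\ot1$ kills only the first. The dual statement holds for $\tau$.

Let $M$ be a word with top $\lambda$, and put $n=\lambda_i\ge2$. The spaces $\Hom(\Delta(\lambda-\alpha),M)$ and $\Hom(M,\nabla(\lambda-\alpha))$ have dimension $n-1$. Let $e$ be the corank of their pairing. Work modulo weights below $\lambda-\alpha$. The indecomposable summand of $M$ with top $\lambda$ has a subobject $L(\lambda-\alpha)^e$ with quotient $\nabla(\lambda)$, and a subobject $\Delta(\lambda)$ with quotient $L(\lambda-\alpha)^e$. By indecomposability the first subobject lies in the second. Nonnegativity of characters gives $e\le1$. If $e=0$, then $\nabla(\lambda)$ has no factor $L(\lambda-\alpha)$.

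Suppose that $z_i=0$. Placing $\sigma$ and $\tau$ in the $n-1$ possible positions gives a diagonal pairing matrix, whose entries are nonzero multiples of $\tau\sigma$. If $\tau\sigma=0$, then $e=2$ for $n=3$, which is impossible. So $e=0$ for every $\lambda$, contrary to the hypothesis.
\end{proof}

\begin{lem}\label{lem:Omega}
Let $\cC$ be nondegenerate. Then $\Omega=1$ if the rank is at most $2$, if $\operatorname{char}k=2$, or if $\tau\sigma\ne0$ at some short simple root.
\end{lem}

\begin{proof}
The first case is clear. Moving $k_\eta$ across $\sigma$ or $\tau$ multiplies it by a scalar, say $\chi(\eta)$ or $\chi'(\eta)$. Comparing the two ways of moving $k_\eta\ot k_{\eta'}$ across $\sigma$ gives $\Omega(\eta,\eta',D)=\Omega(\eta,\eta',2\varpi)$. Thus $\Omega(\eta,\eta',\alpha)=1$ for $\eta,\eta'\in\Phi$.

The isomorphisms $z_i$ and $z_i'$ are multiples of the transpositions of $k_D$ and $V$. Moving $k_\eta$ across them gives
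\[
\chi(\eta)\chi'(\eta)=\Omega(\eta,D,\varpi)=\Omega(\eta,\varpi,D).
\]
This scalar has square $1$, and it equals $1$ if $\tau\sigma\ne0$. When it equals $1$ for all $\eta$, we get $\Omega(\alpha,\cdot,\cdot)=1$.

If $\Omega(\alpha_j,\cdot,\cdot)=1$ and $b_{ij}=1$, then $X=\Z\alpha_j+\Z\Phi$, so $\Omega(\alpha_i,\cdot,\cdot)=1$ as well. Every node is reached from a short one by such steps. Hence $\Omega$ factors through $X/Q$, which is generated by two elements.
\end{proof}

\begin{prop}\label{prop:levi}
Suppose that $z_i\ne0$ and $m$ is associative. For suitable $(q_i,\chi_i)$, the category $\cL$ is monoidally equivalent to the category of finite dimensional $i$-modules whose composition factors have highest weights in $X^+$. The equivalence takes $c,m,d$ to the maps normalized by highest weight vectors.

The pair may be replaced by $(q_i^{-1},\chi_i)$ or by $(-q_i,(-1)^{\alpha_i^\vee}\chi_i)$. Multiplying $m$ by a bicharacter $B$ multiplies $\chi_i$ by $B(\cdot,\alpha_i)/B(\alpha_i,\cdot)$.
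\end{prop}

\begin{proof}
By associativity, $m$ identifies coherently all words with the same top. Rescale $\tau$ so that $z_i=1$. The computations in \ref{ss:levi} and Lemma \ref{lem:Omega} then give
\begin{equation}\label{eq:TL}
1_{k_\eta}\ot\sigma=\chi(\eta)\,\sigma\ot1_{k_\eta},\quad
1_{k_\eta}\ot\tau=\chi(\eta)^{-1}\tau\ot1_{k_\eta},\quad
z_i'=\chi(D),\quad\tau\sigma=-\delta,
\end{equation}
for a character $\chi$ of $\Phi$ and a scalar $\delta$. These rules reduce every composite of $\sigma$'s and $\tau$'s to a multiple of a Temperley--Lieb diagram. The coefficient depends only on $(\chi,\delta)$.

We claim that the diagrams are bases of the Hom spaces between words. For a word $M$, the good filtration of $M$ filters $\Hom(\Delta(\lambda),M\ot V)$ in two steps, coming from $\nabla(\lambda-\varpi)$ and $\nabla(\lambda-\varpi+\alpha)$. The first is reached by adding a through strand. The second is reached by adding a cup at the right end; the cup survives the multiplication onto $\nabla(\lambda-\varpi+\alpha)$ because $z_i\ne0$. By induction, cup diagrams give a basis of $\Hom(\Delta(\lambda),M)$. Dually, cap diagrams give a basis of $\Hom(M,\nabla(\lambda))$. Composing the two gives a basis of the maps between tilting objects, as in \cite{AST}.

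Thus $(\chi,\delta)$ determines the monoidal category of tilting objects. It then determines $\cL$, since the bounded homotopy category of tilting objects is the derived category of $\cL$, and the order determines the standard and costandard objects in it.

Extend $\chi$ to a character $\chi_i$ of $X$ with $\chi_i(\varpi)^2=\chi(D)$, and solve $\chi_i(\varpi)(q_i+q_i^{-1})=\delta$. For $i$-modules, with $v_-=F_iv_+$ in $V$, take
\[
\sigma(1)=v_+\ot v_--K_i^+(\varpi)\,v_-\ot v_+,\qquad\tau(v_-\ot v_+)=1,\quad\tau(v_+\ot v_-)=-K_i^-(\varpi).
\]
These satisfy \eqref{eq:TL} with the same $(\chi,\delta)$, which gives the equivalence. The remaining assertions are read off from \eqref{eq:TL} and the normalization $z_i=1$.
\end{proof}

\begin{cor}\label{cor:nobraid}
For sporadic $\q$ over $\C$, the category $\Rep(\q)$ has no braiding. In particular, it is not monoidally equivalent to the module category of any of Lusztig's quantum groups.
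\end{cor}

\begin{proof}
By Lemma \ref{lem:unique}, applied to $i$-modules, the pair attached to $\Rep(\q)$ at $i$ is the given $(q_i,\chi_i)$. A braiding would act on tops by a bicharacter $B$ and would descend to $\cL$. Its naturality with respect to $\sigma$ gives $\chi_i(\eta)=B(\alpha,\eta)=B(\eta,\alpha)^{-1}$ for $\eta\in\Phi$.

Write the braiding on $V\ot V$ as $a+b\sigma\tau$. Passing $V$ across $\sigma$ in the two directions gives $ab\,\chi_i(D)=B(\varpi,D)$ and $ab=B(D,\varpi)$. Hence $\chi_i^2=B(\alpha_i,\cdot)/B(\cdot,\alpha_i)$ on all of $X$, and so $p_{ij}^2=1$ for all $i,j$. But $p_{ij}^2=q^2\ne1$ on the multiple bond.
\end{proof}

\section{Reconstruction in higher ranks}\label{sec:class}\noindent
We assume that $\cC$ is nondegenerate and $\Omega=1$. Let $\q$ be the parameter given by Proposition \ref{prop:levi}. We construct a functor $\cC\to\Rep(\q)$.

\subsection{}
Put $M(\lambda,\mu;Y)=\Hom(\Delta(\lambda),\nabla(\mu)\ot Y)$. Maps $a\colon\Delta(\lambda')\to Z\ot\Delta(\lambda)$ and $b\colon Z\ot\nabla(\mu)\to\nabla(\mu')$ define an operator
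\[
\op ba\colon M(\lambda,\mu;Y)\to M(\lambda',\mu';Y),\qquad f\mapsto(b\ot1)(1\ot f)a .
\]
Composites have the same form, and a morphism between auxiliary objects $Z$ can be moved from $a$ to $b$. Let $\bar m=m(c\ot1)$. The operators $T_\eta=\op{\bar m}d$, with $Z=\Delta(\eta)$, satisfy $T_\eta T_{\eta'}=T_{\eta+\eta'}$. Define
\[
\Psi(Y)_\nu=\varinjlim_\mu M(\mu+\nu,\mu;Y).
\]
The functor $\Psi$ is left exact, and it is exact on good objects.

\begin{lem}\label{lem:Psi}
Let $Y,Y'$ be good.

{\rm(a)} $\Psi(Y\ot Y')$ has a natural filtration with associated graded space $\Psi(Y)\ot\Psi(Y')$, increasing with the height of the first factor.

{\rm(b)} $\Psi(Y)$ has character $\ch Y$, and $M(\mu+\nu,\mu;Y)\to\Psi(Y)_\nu$ is bijective for deep $\mu$.
\end{lem}

\begin{proof}
A good object $N$ has a canonical filtration by height, whose layers are sums of the objects $\Hom(\Delta(\lambda),N)\ot\nabla(\lambda)$. Let $g\colon\Delta(\eta)\ot N\to N'$ be a map to a good object. Then $g$ raises the filtration by at most $\hgt\eta$. By comparing tops, it induces on the layers the map
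\begin{equation}\label{eq:layer}
\big(f\mapsto g(1\ot f)d\big)\ot\bar m .
\end{equation}
Apply this to $N=\nabla(\mu)\ot Y$. Tensoring with $Y'$ filters $M(\lambda,\mu;Y\ot Y')$, with layers $M(\zeta,\mu;Y)\ot M(\lambda,\zeta;Y')$. By \eqref{eq:layer}, $T_\eta$ acts on these as $T_\eta\ot T_\eta$. This proves (a).

For deep $\mu$, the dimension of $M(\mu+\nu,\mu;Y)$ is the coefficient of $e^\nu$ in $\ch Y$. So it suffices to prove $\dim\Psi(Y)\ge y$, where $y$ is the sum of the coefficients of $\ch Y$. The class of $(c\ot c)d$ shows that $\Psi(\nabla(\lambda))\ne0$. Hence $(\dim\Psi Y)^n=\dim\Psi(Y^{\ot n})$ is at least the number of $\nabla$-factors of $Y^{\ot n}$. By Weyl's dimension formula, this number is at least $y^n$ divided by a polynomial in $n$. Now let $n\to\infty$.
\end{proof}

Every object embeds in a good one, so $\Psi$ has finite dimensional values.

\subsection{}
Call $\op ba$ an \emph{$i$-operator} if $Z$ has a top which is congruent to both $\lambda'-\lambda$ and $\mu'-\mu$ modulo $\Z\alpha_i$. By \ref{ss:levi} and Proposition \ref{prop:levi}, the maps $a$ and $b$ may then be viewed as maps of $i$-modules. So the operator also acts on $M(\lambda,\mu;Y)$ for $i$-modules $Y$.

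Write $v$ for normalized highest weight vectors and $\xi$ for the dual covectors. For an $i$-module $Y$, the map $f\mapsto(\xi\ot1)f(v)$ embeds $M(\lambda,\mu;Y)$ in $Y_{\lambda-\mu}$. It commutes with the $T_\eta$ and is bijective for large $\mu_i$; see \cite[31.2]{Lu}.

\begin{lem}\label{lem:transfer}
If a sum of $i$-operators $\op{b_t}{a_t}\colon M(\lambda,\mu;Y)\to M(\lambda',\mu';Y)$ vanishes for all $i$-modules $Y$, then its image in $\Psi(Y)$ vanishes for all $Y\in\cC$.
\end{lem}

\begin{proof}
In the rigid category of $i$-modules, put $Z_0=\Delta(\lambda')\ot\Delta(\lambda)^\vee$, and let $a_0\colon\Delta(\lambda')\to Z_0\ot\Delta(\lambda)$ be given by coevaluation. Each $a_t$ equals $(g_t\ot1)a_0$ for some $g_t\colon Z_0\to Z_t$. The sum is therefore $\op{b_0}{a_0}$, with $b_0=\sum b_t(g_t\ot1)$. Its value on the coevaluation element for $Y=\nabla(\mu)^\vee\ot\Delta(\lambda)$ is the adjoint of $b_0$. Hence $b_0=0$.

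After composing with $T_\eta$ for a large $\eta\in\Phi$, we may assume that $Z_0$ lies in $\cL$. Lift $Z_0$ and the $g_t$ to $\cC$ by the left adjoint of the quotient functor. By \ref{ss:levi}, the map $a_0$ lifts too, and the identities $a_t=(g_t\ot1)a_0$ and $b_0=0$ remain true in $\cC$.
\end{proof}

\begin{prop}\label{prop:functor}
$\Psi$ is a functor $\cC\to\Rep(\q)$. For good objects $Y_1,Y_2,Y_3$, the modules $\Psi(Y_r\ot\cdots\ot Y_s)$ form a product system, after splitting the filtrations of Lemma \ref{lem:Psi}.
\end{prop}

\begin{proof}
We use maps of $i$-modules
\[
u\colon\Delta(\eta+\lambda-n\alpha_i)\to\Delta(\eta)\ot\Delta(\lambda),\qquad
e\colon\Delta(\eta)\ot\nabla(\mu)\to\nabla(\eta+\mu-n\alpha_i),
\]
characterized by
\[
(\xi\ot1)u(v)=F_i^{(n)}v,\qquad\xi e(v\ot x)=(-1)^nq_i^{n(n-1)}K_i^+(\mu)^{-n}\,\xi(E_i^{(n)}x).
\]
By \cite[31.2]{Lu} and duality they exist when $\eta_i,\lambda_i,\mu_i\ge n$, provided, in the case of $u$, that the rank one Weyl module of highest weight $\eta_i$ is simple. There are arbitrarily large such $\eta_i$.

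By \eqref{eq:cop}, the operators $\op{\bar m}u$ and $\op ed$ induce $F_i^{(n)}$ and $E_i^{(n)}$ on any $i$-module. For the second, use the fact that $f(v)$ is killed by all $E_i^{(a)}$ with $a>0$. By Lemma \ref{lem:transfer}, they give well defined natural operators on $\Psi(Y)$ satisfying \ref{ss:def}(a), (c).

Let $i\ne j$. Represent $F_i^{(n)}$ using $\eta\in\N\varpi_i$, and $E_j^{(n')}$ using $\eta'\in\N\varpi_j$. In either order the composite is an operator $\op ba$ whose auxiliary object is a tensor product of $\Delta(\eta)$ and $\Delta(\eta')$. The map $a$ is built from $u$ and $d$, and can be computed among $i$-modules. The map $b$ is built from $e$ and $\bar m$, and can be computed among $j$-modules. The characterizations above give $a=(d\ot1)u$ and $b(d\ot1)=e$, where $u$ and $e$ now belong to $\eta+\eta'$. So both composites equal $\op eu$, which proves \ref{ss:def}(b).

By \eqref{eq:layer}, the leading terms of these operators on $\Psi(Y_1\ot Y_2)$ are $1\ot F_i^{(n)}$ and $E_i^{(n)}\ot1$. Thus any splitting makes it a product. On $\Psi(Y_1\ot Y_2\ot Y_3)$ there is one filtration for each cut. The height filtration is exact on good objects, so each induces on the associated graded space of the other the filtration already defined. Given splittings for the two pairs, we may therefore split both filtrations compatibly with them.
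\end{proof}

\begin{lem}\label{lem:param}
The choices in Proposition \ref{prop:levi} can be made so that $\q$ is standard or sporadic.
\end{lem}

\begin{proof}
Let $i\ne j$ and $n=b_{ij}+1$. Take $\nu\in X^+$ with $\nu_i=n$, and a highest weight vector $v\in\Psi(\nabla(\nu))$. Then $F_i^{(n)}v\ne0$, while $\Sigma_{1,n}(1)v=0$ by Lemma \ref{lem:serre}. Applying $E_j$ as in \eqref{eq:Ej} gives
\[
\textstyle\sum_s(-1)^s\qb ns_ip_{ij}^{-s}f(b_{ji}s)=0
\]
for $f(s)=[\nu_j+s]_j$. As $\nu_j\ge0$ is arbitrary, this holds for all $f\in\cE_1(q_j)$. Taking $f(s)=q_j^{\pm s}$ gives
\begin{equation}\label{eq:constraint}
p_{ij}^{-1}q_j^{\pm b_{ji}}\in\{q_i^{\,b_{ij}-2t}:0\le t\le b_{ij}\}\qquad\text{for both signs.}
\end{equation}
In particular $p_{ij}=1$ if $i$ and $j$ are not joined.

Traverse the Dynkin diagram from a short root, by steps $j\to i$ with $b_{ij}=1$. Write $p=p_{ij}$ and $b=b_{ji}$. After inverting $q_i$ if necessary, \eqref{eq:constraint} gives $q_i=p^{-1}q_j^b$. If $p^2=1$, the sign change at $i$ lets us arrange $p=1$, and then $q_i=q_j^b$.

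Suppose that $p^2\ne1$. The other sign in \eqref{eq:constraint} forces $q_j^{2b}=1$. Interchanging $i$ and $j$ shows that $p^2$ is a power of $q_j^2$. Thus $b=\ell>1$, and $q_j^2$, $p^2$, $q_i^2$ all have order $\ell$. If $\ell=2$, then $p$ and all the $q_l$ have order $4$, and by inversions we make every $q_l$ equal to $-p$. If $\ell=3$, sign changes make $q_i$ and $q_j$, hence $p$, of order $3$, and inversions then give $q_i=q_j=p$.

Finally, every alternating bicharacter of $Q$ extends to $X$. So we may rescale $m$ to obtain $\kappa_{ij}=1$ for $i<j$. Then the $\chi_i$ are trivial on $Q$ if all $p_{ij}=1$, and have $\ell$-power order otherwise.
\end{proof}

\subsection{Steinberg modules}\label{ss:St}
From now on we assume $k=\C$ if $\q$ is sporadic. Then $\Rep(\q)$ is a Weyl category; we mark its objects by a subscript $\q$. We need two facts.

(a) $\Delta_\q(\mu)$ is simple for some $\mu\ne0$.

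(b) Given $h$, there are arbitrarily deep $\mu$ for which $\Delta_\q(\mu)$ and $L_\q(\mu)$ agree in all weights $\mu-\beta$ with $\hgt\beta\le h$.

\noindent
In the sporadic case take $\mu=(\ell^r-1)\rho$, since the reduction of $\Delta_\q(\mu)$ is then simple. In the standard case either $\Rep(\q)$ is semisimple or (a) is the simplicity of the Steinberg module; see \cite{An} and \cite[II.3.18]{Ja}.

For (b) we use \cite[Prop.~1.9]{DK}. In a basis of divided powers, the determinant of the contravariant form on the Verma module in weight $\mu-\beta$ is, up to a unit,
\[
\prod_{\alpha>0}\prod_{n\ge1}\bigg(\frac{[\langle\alpha^\vee,\mu+\rho\rangle-n]_\alpha}{[n]_\alpha}\bigg)^{P(\beta-n\alpha)},
\]
where $P$ is Kostant's partition function. Take $\mu+\rho=N\rho$ with $N$ large and sufficiently divisible. Each ratio that occurs is then a unit times $w+w^2+\dots+w^{N'-1}$, where $w=q_\alpha^{2n}$ and $N'=\langle\alpha^\vee,N\rho\rangle/n$. This is nonzero in $k$, since $N'>1$ is divisible by the order of $w$ if that is finite, and by $\operatorname{char}k$ if that is positive.

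\begin{lem}\label{lem:exact}
The functor $\Psi$ is exact and preserves characters.
\end{lem}

\begin{proof}
Every object $Y$ has a finite coresolution $Y^\bullet$ by good objects. Put $R^n_\nu(Y)=H^n(\Psi(Y^\bullet)_\nu)$. By Lemma \ref{lem:Psi}, this equals $\Ext^n(\Delta(\eta+\nu),\nabla(\eta)\ot Y)$ for deep $\eta$, and the Euler characteristic is the coefficient of $e^\nu$ in $\ch Y$. We prove that $R^n_{\lambda-\beta}(L(\lambda))=0$ for all $n>0$ and all $\lambda$. This is clear unless $\beta\in Q^+$, and we use induction on $h=\hgt\beta$.

The inductive hypothesis for the factors of $\nabla(\lambda)/L(\lambda)$ gives the vanishing for $n\ge2$. For $Y$ with top $\lambda$, put
\[
e(Y)=\dim R^1_{\lambda-\beta}(Y)=\dim\Psi(Y)_{\lambda-\beta}-(\ch Y)_{\lambda-\beta},
\]
and put $e(\lambda)=e(L(\lambda))$. Then $e(Y)\le e(\lambda)$. Since $\ch L(\lambda)$ is nonnegative and $\Psi L(\lambda)\subseteq\Psi\nabla(\lambda)$, we have the uniform bound $e(\lambda)\le P(\beta)$.

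The kernel of $m\colon\nabla(\eta)\ot\nabla(\mu)\to\nabla(\eta+\mu)$ is filtered by lower costandard objects. Tensor with $L(\lambda)$ and use the vanishing of $R^2$. This gives
\begin{equation}\label{eq:mono}
e(\lambda)\le e(\nabla(\mu)\ot L(\lambda))\le e(\lambda+\mu).
\end{equation}

Now take $\mu$ as in \ref{ss:St}(b), and let $v$ be the highest weight vector of $\Psi L(\mu)$. Down to depth $h$ we have $\ff v=\Psi L(\mu)=\Psi\nabla(\mu)$. If $f$ represents $y\in\Psi L(\lambda)$, then $(f\ot c)d$ represents an element of $\Psi(L(\lambda)\ot L(\mu))$. Its leading term in $\Psi(\nabla(\lambda)\ot\nabla(\mu))$ is $y\ot v$. Applying $x\in\ff$ gives an element with leading term $y\ot xv$. Counting dimensions, we obtain
\[
e(\lambda+\mu)\ge e(L(\lambda)\ot L(\mu))\ge e(\lambda)+e(\mu).
\]
Since $e$ is bounded, $e(\mu)=0$. Such $\mu$ can be arbitrarily deep, so \eqref{eq:mono} gives $e(\lambda)=0$ for all $\lambda$.
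\end{proof}

\begin{thm}\label{thm:class}
Let $\cC$ be a nondegenerate Weyl category over $k$ with $\Omega=1$. Its parameter $\q$ may be taken to be standard or sporadic.

{\rm(a)} If $\q$ is standard, then $\cC$ is monoidally equivalent to a cocycle twist of the category of finite dimensional modules for Lusztig's quantum group over $k$.

{\rm(b)} If $\q$ is sporadic and $k=\C$, then $\cC$ is monoidally equivalent to the category $\Rep(\q)$ of Theorem \ref{thm:sporadic}.

\noindent
The equivalences preserve characters. In both cases $\cC$ is rigid.
\end{thm}

\begin{proof}
The first assertion is Lemma \ref{lem:param}. By Proposition \ref{prop:functor} and Lemma \ref{lem:unique}, $\Psi$ is monoidal on good objects. It is exact, and the injective objects of each truncation of $\cC$ are good. So the monoidal structure extends uniquely to all objects. Since $\Psi$ preserves characters, it is also faithful.

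Let $\Lambda$ be the set of $\lambda$ with $\Psi\nabla(\lambda)\cong\nabla_\q(\lambda)$. By characters, $\Lambda$ contains every $\lambda$ for which $\Delta_\q(\lambda)$ is simple. Suppose that $\lambda,\mu\in\Lambda$, and put $N=\nabla(\lambda)\ot\nabla(\mu)$. Then $\Psi N$ is good. For each $\pi$, the functor $\Psi$ takes the largest subobject of $N$ with factors in $\pi$ into the corresponding submodule of $\Psi N$. The two have the same character, so they coincide. Hence every $\nu$ occurring in a good filtration of $N$ lies in $\Lambda$.

By \ref{ss:St}(a), $\Lambda$ contains a nonzero weight, and it contains all minuscule weights. Every Weyl character occurs in a product of the corresponding characters, so $\Lambda=X^+$. In the same way $\Psi\Delta(\lambda)\cong\Delta_\q(\lambda)$ for all $\lambda$.

Thus $\Psi$ is bijective on all the groups $\Ext^n(\Delta(\lambda),\nabla(\mu))$. It is therefore an equivalence of bounded derived categories and, being exact, an equivalence $\cC\to\Rep(\q)$. Part (a) now follows from \ref{ss:standard}.
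\end{proof}

\begin{cor}\label{cor:modular}
Let $p$ be any prime. Let $\cC$ be any Weyl category whose simple objects have the characters of the simple $G$-modules in characteristic $p$. Then $\operatorname{char}k=p$, and $\cC$ is monoidally equivalent to a cocycle twist of the category of finite dimensional $G_k$-modules.
\end{cor}

\begin{proof}
The object $\nabla(p\varpi_i)$ has the composition factor $L(p\varpi_i-\alpha_i)$, so $\cC$ is nondegenerate by Lemma \ref{lem:z}. The form $\Omega$ is trivial on the span of $\varpi_i$ and $D$. Hence the proof of Proposition \ref{prop:levi} applies to the words in $V$ and $k_D$.

It follows that quantum $\mathfrak{sl}_2$ over $k$ at $q_i$ has simple Weyl modules at the same highest weights $n$ as $SL_2$ in characteristic $p$. The first $n$ at which simplicity fails is the quantum characteristic, so this equals $p$. Among the weights $n=ap-1$, simplicity first fails at $a=\operatorname{char}k+1$, and never fails if $\operatorname{char}k=0$. Thus $\operatorname{char}k=p$, and consequently $q_i^2=1$.

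Now $\Omega=1$ by Lemma \ref{lem:Omega}. The parameter is standard, and we may take $q=1$. Apply Theorem \ref{thm:class}(a).
\end{proof}

\begin{thebibliography}{MPS}
\bibitem[AS]{AS} M.~Alqady and M.~Stroi\'nski, \emph{A coboundary Temperley--Lieb category for $\mathfrak{sl}_2$-crystals}, J. Lond. Math. Soc. 112 (2025); arXiv:2502.05732.
\bibitem[An]{An} H.~H.~Andersen, \emph{The strong linkage principle for quantum groups at roots of $1$}, J. Algebra 260 (2003).
\bibitem[AST]{AST} H.~H.~Andersen, C.~Stroppel and D.~Tubbenhauer, \emph{Cellular structures using $U_q$-tilting modules}, Pacific J. Math. 292 (2018).
\bibitem[DK]{DK} C.~De Concini and V.~G.~Kac, \emph{Representations of quantum groups at roots of $1$}, Progr. Math. 92, Birkh\"auser, 1990.
\bibitem[Do]{Do} S.~Donkin, \emph{On Schur algebras and related algebras I}, J. Algebra 104 (1986).
\bibitem[DG]{DG} S.~Doty and A.~Giaquinto, \emph{Cellular bases of generalized $q$-Schur algebras}, arXiv preprint, 2010.
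\bibitem[Dr]{Dr} V.~G.~Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990).
\bibitem[FH]{FH} E.~Frenkel and D.~Hernandez, \emph{Langlands duality for representations of quantum groups}, Math. Ann. 349 (2011); arXiv:0809.4453.
\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, \emph{Tensor structures arising from affine Lie algebras III, IV}, J. Amer. Math. Soc. 7 (1994).
\bibitem[KW]{KW} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. 16, Amer. Math. Soc., 1993.
\bibitem[Lu]{Lu} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[MW]{MW} L.~Martirosyan and H.~Wenzl, \emph{Reconstruction of tensor categories of type $G_2$}, arXiv:2510.09922.
\bibitem[MPS]{MPS} K.~Morrison, E.~Peters and N.~Snyder, \emph{Categories generated by a trivalent vertex}, Selecta Math. 23 (2017); arXiv:1501.06869.
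\bibitem[NT]{NT} S.~Neshveyev and L.~Tuset, \emph{Notes on the Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the category of $U_q\mathfrak g$-modules}, Algebr. Represent. Theory 14 (2011).
\bibitem[NY]{NY} S.~Neshveyev and M.~Yamashita, \emph{Twisting the $q$-deformations of compact semisimple Lie groups}, arXiv:1305.6949.
\bibitem[Pa]{Pa} J.~Paradowski, \emph{Filtrations of modules over the quantum algebra}, Proc. Sympos. Pure Math. 56, Part 2, Amer. Math. Soc., 1994.
\bibitem[SS]{SS} N.~Snyder and B.~Spencer, \emph{Skein theory and deformations}, arXiv:2609.19329.
\bibitem[TW]{TW} I.~Tuba and H.~Wenzl, \emph{On braided tensor categories of type $BCD$}, J. reine angew. Math. 581 (2005).
\end{thebibliography}
\end{document}
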